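\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assu}{Assumption}
\newtheorem*{ques*}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\sO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
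\newcommand{\cY}{\mathcal Y}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\FF}{\mathfrak F}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[Gromov--Witten theory of Hamiltonian fibrations]{Characteristic classes and Gromov--Witten theory of Hamiltonian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for a fixed base and fiber, the descendant Gromov--Witten invariants of a Hamiltonian fibration depend only on its rational characteristic classes and on its topological type over surfaces. This holds in every genus. The base and the fiber are arbitrary closed symplectic manifolds, and the structure group need not reduce to a Lie group. Fan's theorem on projective bundles is the case of $U(r)$ acting on $\Pp^{r-1}$.
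\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

Fan \cite{F1} proved that $\Pp(V_1)$ and $\Pp(V_2)$ have the same Gromov--Witten invariants when $V_1,V_2$ are vector bundles on a smooth projective variety with the same rank and Chern classes. He asked for an extension to $\Pp^n$-fibrations in \cite{F1}, and to other fibers in \cite{F2}. The general problem is the following.

\begin{ques*}
Two fibrations have the same base and the same fiber. Which topological data have to agree for their total spaces to have the same Gromov--Witten invariants?
\end{ques*}

We give an answer for all Hamiltonian fibrations.

\begin{thmx}[see Theorem \ref{main}]\label{thmA}
Let $S$ and $F$ be closed connected symplectic manifolds. Let $X_1,X_2\to S$ be Hamiltonian fibrations with fiber $F$, classified by $f_1,f_2:S\to B\Ham(F)$. Suppose that
\begin{enumerate}
\item their rational characteristic classes agree: $f_1^*=f_2^*$ on $H^*(B\Ham(F);\Q)$;
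\item their types over surfaces agree: $f_{1*}=f_{2*}:H_2(S;\Z)\to\pi_1\Ham(F)$.
\end{enumerate}
Then there is a canonical ring isomorphism $\FF:H^*(X_1;\Q)\to H^*(X_2;\Q)$, inducing an identification $\Psi$ of curve classes, such that
\[
\langle\psi^{k_1}\alpha_1,\ldots,\psi^{k_n}\alpha_n\rangle_{g,n,A}^{X_1}
=\langle\psi^{k_1}\FF(\alpha_1),\ldots,\psi^{k_n}\FF(\alpha_n)\rangle_{g,n,\Psi(A)}^{X_2}
\]
for all $g,n,k_i\geq0$, all $\alpha_i\in H^*(X_1;\Q)$ and all $A\in H_2(X_1;\Q)$.
\end{thmx}

One may replace $B\Ham(F)$ by any simply connected space through which both maps factor. For $BU(r)$, condition (1) is the equality of rational Chern classes, and it implies (2).

\subsection{Background}
Split projective and toric bundles can be studied through the fiberwise torus action \cite{MP,Br,CGT}. For nonsplit bundles, Fan's theorem was followed by genus zero mirror theorems, due to Iritani and Koto \cite{IK} for projective bundles and to Ciocan-Fontanine and Koto \cite{CK} for partial flag bundles. The preprint \cite{O} shows that Virasoro constraints pass from a base to a projective bundle. Fan \cite{F2} extended his comparison, in genus zero, to $\Pp^n$-fibrations with equal Brauer classes. All these results concern a projective base and a linear algebraic structure group.

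In symplectic geometry, Hyvrier \cite{Hy} obtained a product formula for certain genus zero invariants of relatively semipositive Hamiltonian fibrations. Hirschi and Swaminathan \cite{HS} treated trivial fibrations in all genera.

\subsection{Techniques and difficulties}
The proof in \cite{F1} uses a master space with a $\C^*$-action. Nothing of this kind is available for $\Ham(F)$. Moreover, maps to $B\Ham(F)$ are not determined by cohomology, even up to rational homotopy, so we cannot expect to deform one fibration into the other.

Let $\cU(B)$ be the space of nodal curves, not necessarily stable, with a \emph{continuous} map to a space $B$. If $B$ carries a Hamiltonian fibration, counting holomorphic sections over such curves gives cohomology classes on $\cU(B)$. This extends constructions of Seidel \cite{Se}, Lalonde--McDuff--Polterovich \cite{LMP}, L\^e--Ono \cite{LO} and Savelyev \cite{Sa}. The invariants of $X_i$ are integrals of these classes over the virtual cycle of $S$.

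The main step is then purely topological. Under conditions (1) and (2), the maps $f_1$ and $f_2$ have the same effect on \emph{every} rational cohomology class of $\cU(B)$ (Corollary \ref{cor:top}). Unstable curves are essential here. They make cotangent line classes into non-zero-divisors, so that we may invert them. After this, by a variant of Goodwillie's theorem \cite{G1}, the loops in $B$ remember only $\pi_2(B)$, and a small disc in the curve becomes independent of its complement.

The idea that nodal curves trivialize a circle action appears in \cite{DC}. Our analysis of wedges of spheres is modeled on Goodwillie's computation of the derivatives of mapping spaces \cite{G2}. For virtual classes we follow \cite{AMS,HS}.

\subsection{Consequences and remarks}
For algebraic varieties we obtain the following.

\begin{thmx}[see Theorem \ref{alg}]
Let $Y\to B$ be a smooth projective morphism with connected fibers to a smooth simply connected variety. Let $S$ be smooth and projective. The Gromov--Witten invariants of $S\times_BY$ depend on the morphism $S\to B$ only through the induced maps on $H^*(-;\Q)$ and $H_2(-;\Z)$.
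\end{thmx}

The family need not be isotrivial. Section \ref{section:appl} also answers \cite[Question 1]{F1} on $\Pp^n$-fibrations in all genera.

Condition (2) cannot be omitted. The Hirzebruch surfaces $\mathbb F_0$ and $\mathbb F_1$ over $\Pp^1$ satisfy (1), but the exceptional curve of $\mathbb F_1$ corresponds to a nonintegral class on $\mathbb F_0$.

On the other hand, Theorem \ref{thmA} applies to fibrations which differ rationally. For $F=S^2\times S^2$ with ratio of areas in $(1,2]$, the group $\pi_5B\Ham(F)$ contains a Whitehead product of infinite order \cite{AM}. Compose it with $T^6\to T^5\to S^5$, a projection followed by a map of degree one. The resulting classifying map is rationally essential, and yet the fibration has the invariants of $T^6\times F$.

To define $\FF$ we need the Leray--Hirsch property for Hamiltonian fibrations. It was conjectured in \cite{LM}, where the cases of Lie structure groups and of various bases are treated; see also \cite{BPX}. We include a proof, since it follows quickly from the same tools.

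Our result is a comparison theorem. We do not obtain a formula in terms of the numerical invariants of $S$, and we do not treat symplectic fibrations that are not Hamiltonian.

\section{Statement of the main theorem}\label{section:main}

Homology and cohomology have rational coefficients unless we say otherwise. Let $S,F$ be closed connected symplectic manifolds. Let $B$ be a simply connected CW complex and $Y\to B$ a bundle with fiber $F$ and structure group $\Ham(F)$. For $f_1,f_2:S\to B$, put $X_i=f_i^*Y$, with natural maps $\pi_i:X_i\to S$ and $\tilde f_i:X_i\to Y$. A coupling form plus a large multiple of $\pi_i^*\omega_S$ is symplectic on $X_i$, and all such forms lie in one deformation class. We assume
\begin{equation}\label{eqn:hyp}
f_1^*=f_2^*\ \text{ on } H^*(B;\Q),\qquad f_{1*}=f_{2*}\ \text{ on } H_2(S;\Z).
\end{equation}

\begin{prop}\label{prop:split}
The restriction $H^*(Y)\to H^*(F)$ is surjective.
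\end{prop}

This is proved in Section \ref{section:proof}. It gives $H^*(X_i)=H^*(S)\otimes_{H^*(B)}H^*(Y)$. Hence there is a ring isomorphism
\[
\FF:H^*(X_1)\to H^*(X_2),\qquad \pi_1^*\sigma\cdot\tilde f_1^*\eta\mapsto\pi_2^*\sigma\cdot\tilde f_2^*\eta .
\]
Define $\Psi:H_2(X_1)\to H_2(X_2)$ by $(\FF(D),\Psi(A))=(D,A)$. An invariant in a rational class $A$ means the sum over its integral lifts.

\begin{thm}\label{main}
If \eqref{eqn:hyp} holds, then for all $g,n,k_i\ge0$, $\alpha_i\in H^*(X_1)$ and $A\in H_2(X_1)$,
\[
\langle\psi^{k_1}\alpha_1,\ldots,\psi^{k_n}\alpha_n\rangle_{g,n,A}^{X_1}
=\langle\psi^{k_1}\FF(\alpha_1),\ldots,\psi^{k_n}\FF(\alpha_n)\rangle_{g,n,\Psi(A)}^{X_2}.
\]
\end{thm}

We may take the $1$-skeleton of $B$ to be a point. The $f_i$ factor through a finite subcomplex, and \eqref{eqn:hyp} holds in a large enough one, because homology commutes with directed unions. Proposition \ref{prop:split} says that $H_*(F)\to H_*(Y)$ is injective, so it too can be checked over finite subcomplexes. This justifies the following.

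\begin{assu}
From now on $B$ is a finite simply connected complex with a base point. When convenient, we replace it by an open regular neighborhood in $\R^l$, over which $Y$ is smooth.
\end{assu}

\section{Curves with a continuous map}

Fix $g\geq0$ and $n\geq1$. A \emph{curve} is a compact connected nodal curve of genus $g$ with distinct smooth marked points $x_1,\ldots,x_n$. No stability is required. A family over a topological space is one that is locally pulled back from a holomorphic family by a continuous map.

Put $V_0=\C^\infty$ and $V_{i+1}=\Sym^2V_i\oplus\C^\infty$, and embed $\Pp(V_i)$ in $\Pp(V_{i+1})$ by $v\mapsto v^2$. The letter $P$ denotes a finite-dimensional linear subspace of some $\Pp(V_i)$. These form a directed system. Let $\cB_P$ be the space of embedded curves $C\subset P$ with $H^1(C,\sO_P(1))=0$, and write $C_b$ for the curve at $b$. Since $H^1(C,T_P)=0$, this is a complex manifold, and its family is \emph{versal}: the map to the stack of curves is smooth.

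For a space $M$, let $\cU_P(M)$ be the simplicial set whose simplices are pairs of continuous maps $\Delta^k\to\cB_P$ and $\varphi:C_{\Delta^k}\to M$. Set
\[
\cU(M)=\bigcup_P\cU_P(M).
\]
We speak of $\cU(M)$, and of similarly defined objects, as spaces.

If $M$ is open in $\R^l$, uniform approximation shows that $\cU(M)$ is weakly equivalent to the directed union of the manifolds
\begin{equation}\label{eqn:approx}
\{(b,\varphi)\in\cB_P\times E\ :\ \varphi(C_b)\subset M\}.
\end{equation}
Here $E$ is a finite-dimensional vector space of maps $\bigcup P\to\R^l$ which are smooth on each $P$. For any $N$, the pairs $(P,E)$ for which $E$ surjects onto the $1$-jets at any $N$ distinct points of $P$ are cofinal. Codimensions and Thom classes in $\cU(M)$ refer to these manifolds. The cohomology of $\cU(M)$ is the inverse limit of theirs.

\begin{lem}\label{lemma:embed}
Let $C_K$ be a family over a finite complex $K$, given over a subcomplex $K'$ by a map $K'\to\cB_P$. Suppose that some $\sO_P(2^e)$ extends from $C_{K'}$ to a topological line bundle on $C_K$ which has positive degree on every component of every fiber. Then the map extends to a map $K\to\cB_{P'}$ inducing $C_K$, for some $P'\supset P$.
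\end{lem}

\begin{proof}
The holomorphic structures on a topological line bundle over $C$, modulo gauge transformations $e^h$ with $h(x_1)=0$, form an affine space over $H^1(C,\sO)$. These spaces form an affine bundle over $K$. So the fiberwise holomorphic structure extends from $K'$ to $K$.

Raise the bundle to a high power of two. It becomes fiberwise very ample with $H^1=0$, and its sections form a vector bundle on $K$. Extend the given homogeneous coordinates over $K$. They still define an embedding near $K'$. Then add further sections, vanishing over $K'$, to obtain an embedding everywhere.
\end{proof}

\begin{lem}\label{lemma:local}
\begin{enumerate}
\item If $M_\bullet$ is a simplicial object of simply connected CW complexes, then $|\cU(M_\bullet)|\to\cU(|M_\bullet|)$ is a weak equivalence. Realizations are homotopy colimits.
\item Let $M\to M'$ be a rational equivalence of simply connected CW complexes which is injective on $\pi_2$. Let $\cU^\flat(M')\subset\cU(M')$ consist of the maps with $\varphi_*H_2(C;\Z)\subset\pi_2(M)$. Then $\cU(M)\to\cU^\flat(M')$ is a rational homology isomorphism.
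\end{enumerate}
\end{lem}

\begin{proof}
Fix $P$. Call a relatively compact ball $O\subset\cB_P$ good if $C_{\bar O}$ is homotopy equivalent to a curve. Small balls about any point $b$ are good, since their preimages are regular neighborhoods of $C_b$. We claim that
\[
\hocolim_{O\subset O'\text{ good}}\ O\times\Map(C_{\bar O'},M)\longrightarrow\cU_P(M)
\]
is a weak equivalence.

It is enough to treat $M$ open in $\R^l$. By Tietze's theorem we may use, on both sides, maps $\varphi:P\to\R^l$ that send the relevant curves into $M$. The terms on the left then become open subsets of the right side. Those containing $(b,\varphi)$ are indexed by the twisted arrow category of the poset $\{O: b\in O,\ \varphi(C_{\bar O})\subset M\}$. This poset is cofiltered, hence contractible. The claim follows from \cite[Theorem A.3.1]{Lu}. The same proof works with the condition $\flat$ imposed on both sides.

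We are reduced to the functor $\Map(C,-)$ for one curve $C$. Attaching the cells of $C$ builds $\Map(C,M)$ by homotopy pullbacks over $M\times M$ and $\Map(S^1,M)$. Both are connected. Realization commutes with homotopy pullbacks over a levelwise connected base \cite[Theorem B.4]{BF}, which gives (1).

For (2), we have $\pi_0\Map(C,M)=\Hom(H_2(C;\Z),\pi_2M)$. Each component is nilpotent, and its rationalization is the corresponding component of $\Map(C,M_\Q)$ \cite[Theorem II.3.11]{HMR}.
\end{proof}

\section{Localization on loop spaces}

\subsection{The loop space}
Write $\bP=\C\Pp^\infty$, and let $z$ be the first Chern class of its tautological line. Let $\cL_0$ be the space of pairs consisting of a line $L\in\bP$ and a map $\ell$ from the unit circle of $L$ to $B$. This is the Borel construction of the free loop space.

Its universal cover $\cL=\cL(B)$ records in addition a \emph{capping}, that is, a homotopy class of extensions of $\ell$ to the unit disc. The constant loops at the base point form a copy of $\bP$ in $\cL_0$. Its lifts $\bP_k\subset\cL$ are indexed by $k\in\pi_2(B)$.

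\begin{lem}\label{lemma:loop}
There is an isomorphism, natural in $B$,
\[
H^*(\cL)[z^{-1}]\cong\Q[z^{\pm1}]\otimes\Sym H^2(B).
\]
With a suitable sign convention for $k$, the class $x\in H^2(B)$ restricts to $(x,k)z$ on $\bP_k$.
\end{lem}

\begin{proof}
Let $(\Lambda V,d)$ be the minimal model of $B$. By \cite{VB}, $\cL_0$ has the minimal model $\Q[z]\otimes\Lambda(V\oplus\bar V)$, where $|\bar v|=|v|-1$ and
\[
Dv=dv+z\bar v,\qquad D\bar v=-s(dv).
\]
Here $s$ is the derivation with $sv=\bar v$ and $s\bar v=0$. The space $\cL_0$ is nilpotent, so a model of $\cL$ is obtained by setting the generators of degree one equal to zero. After inverting $z$, we can use $Dv$ in place of $\bar v$ for $v\in V^{\geq3}$. The localized cohomology is therefore $\Q[z^{\pm1}]\otimes\Lambda V^2$.

To identify the generators, let $\xi$ be a Hermitian line bundle on $B$. Consider the unit sections of $\ell^*\xi$ which extend to unit sections over the capping, modulo multiplication by $e^{ih}$ with $h$ real of mean zero. They form a circle bundle on $\cL$. On the fiber of $\cL\to\bP$, its class is the pullback of $c_1(\xi)$ by evaluation. So it differs from the corresponding element of $V^2$ by a multiple of $z$, and we may use these classes as generators.

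Over $\bP_k$, the sections in question are functions of winding number $\pm(c_1(\xi),k)$. Each class contains exactly one homogeneous function. Thus the circle bundle is the corresponding power of the tautological one.
\end{proof}

\subsection{Decorated curves}
A \emph{type} $\tau$ of length $N\geq0$ prescribes, for each of $N$ points $y_1,\ldots,y_N$, whether it is a smooth unmarked point, a specified marked point, or a node. Let $a$ be the total number of branches at these points.

A \emph{decorated curve} of type $\tau$ is a curve in some $\cB_P$ with distinct points $y_j$ of the prescribed kinds and an ordering of the branches at each. In addition, each branch has a line $L\in\bP$ and a holomorphic parametrization, centered at $y_j$, by the disc of radius $2$ in $L$. Away from their centers these discs must be disjoint and contain no special points. From now on, ``disc'' means the unit disc. The space of choices of lines and parametrizations is contractible.

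Let $\cV_\tau$ be the space of decorated curves with a map from the complement of the open discs to $B$. Restriction to the boundary circles gives a fibration
\[
\cV_\tau\longrightarrow\cL_0^a .
\]
Indeed, a homotopy is lifted by moving the lines with unitary isotopies and extending the homotopy of loops over the annuli $1\leq|v|\leq2$. Let $\Phi_\tau$ be its fiber and $\tilde\cV_\tau\to\cL^a$ its pullback. Let $Q_\tau(B)\to\bP^a$ be its restriction to constant loops at the base point. Thus $Q_\tau(B)$ parametrizes maps to $B$ which send the discs to the base point.

\begin{lem}\label{lemma:bubble}
The map $H_*(\Phi_\tau)\to H_*(Q_\tau(B))$ is injective. Hence the Serre spectral sequence of $Q_\tau(B)\to\bP^a$ degenerates at $E_2$.
\end{lem}

\begin{proof}
The fiber $\Phi_\tau$ is the locus where all lines equal a fixed line $L^0$. Given a map of a finite pair $(K,K')\to(Q_\tau(B),\Phi_\tau)$, we extend $K'\to\Phi_\tau$ over $K$. This proves the lemma.

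Separate the branches at the $y_j$, and consider one branch with coordinate $v\in L$. Put $\Lambda=\Hom(L^0,L)$. Orthogonal projection is a section $s$ of $\Lambda$ over $K$, with $|s|\le1$ and $s=1$ on $K'$. Its adjoint $s^*$ is a section of $\Lambda^{-1}$. Modify the branch to
\[
\{(v,[p:q])\ :\ [p:q]\in\Pp(L\oplus\Lambda^{-1}),\ v\otimes q=p\otimes s^*\}.
\]
This inserts a rational component where $s=0$. The new center is $v_1=0$, where $v_1=p/q=v/s^*$. Repeat the construction with $v_1$ and the section $s^2$ of $\Lambda^2$. The final coordinate
\[
v_2=v/(s^*s^2)
\]
takes values in $L^0$, and its discs lie over the old ones.

Do this at every branch. Place the marked points at the new centers, glue the nodes there, and pull back the map to $B$. We obtain a family with all lines equal to $L^0$, which is unchanged over $K'$.

It remains to embed this family. Let $\sO_1,\sO_2$ be the dual tautological bundles of the two modifications. They extend over the whole curve by means of the trivializations given by $(v,s^*)$ and $(v_1,s^2)$. The bundle $\sO_1^{2}\otimes\sO_2$ is trivialized over $K'$ and has degree one on both new components. Along the new center it is $\Lambda^2\otimes\Lambda^{-2}$, which is canonically trivial. It therefore descends when nodes are glued; this is the reason for making two modifications. Tensor these bundles with $\sO_P(2^e)$ for large $e$, and apply Lemma \ref{lemma:embed}.
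\end{proof}

Let $M_1,\ldots,M_N$ be finite simply connected complexes containing $B$, with $\pi_2(B)\cong\pi_2(M_j)$ under inclusion. Let
\[
G_\tau(M_1,\ldots,M_N)
\]
be the space of decorated curves with a map that takes values in $B$ outside the open discs, and in $M_j$ on the discs at $y_j$. Write $G_\tau(M)$ when all $M_j=M$, and put $\cU_\tau(B)=G_\tau(B)$.

There is a forgetful map $G_\tau(M)\to\cU(M)$. There is also a map from $G_\tau(M_1,\ldots,M_N)$ to $\tilde\cV_\tau$, since the discs determine cappings. Below, $z$ stands for all the classes $z_1,\ldots,z_a$.

\begin{prop}\label{prop:LH}
\begin{enumerate}
\item The Serre spectral sequence of $\cU_\tau(B)\to B^N\times\bP^a$ degenerates at $E_2$. In particular $H^*(Q_\tau(B))$ is free over $\Q[z]$, and $H^*(\cU_\tau(B))$ surjects onto it.
\item There are classes in $H^*(\tilde\cV_\tau)[z^{-1}]$, indexed by a homogeneous basis of $H^*(\Phi_\tau)$, which for all $M_1,\ldots,M_N$ form a basis of
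\[
H^*(G_\tau(M_1,\ldots,M_N))[z^{-1}]\quad\text{over}\quad H^*(M_1\times\cdots\times M_N)[z^{\pm1}].
\]
The module structure is given by evaluation at the $y_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Invert $z$ in the Serre spectral sequence of $\tilde\cV_\tau\to\cL^a$. The base is simply connected of finite type. By Lemma \ref{lemma:loop},
\[
E_2=\Q[z^{\pm1}]\otimes(\Sym H^2(B))^{\otimes a}\otimes H^*(\Phi_\tau).
\]
The first nonzero differential would be given by a matrix of polynomials. By Lemma \ref{lemma:bubble}, these vanish on every $\bP_{k_1}\times\cdots\times\bP_{k_a}$. That is, they vanish under the substitutions $x\mapsto(x,k_i)z_i$ in the $i$-th factor. These substitutions are Zariski dense. So the localized spectral sequence degenerates.

Consequently each $c\in H^*(\Phi_\tau)$ is the leading term, for the filtration by fiber degree, of a class $\tilde c\in H^*(\tilde\cV_\tau)[z^{-1}]$. Now pull the fibration back to a space $D$ over $\cL^a$ whose cohomology has finite type. The localized spectral sequence still degenerates. As $c$ runs through a basis, the $\tilde c$ form a basis over $H^*(D)[z^{-1}]$.

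Take for $D$ the space of maps on the discs alone, with values in the $M_j$ and boundary values in $B$. The pullback is $G_\tau(M_1,\ldots,M_N)$. If $a_j$ is the number of branches at $y_j$, then $D$ is the homotopy pullback of
\[
\cL(B)^a\longrightarrow\prod_j\cL(M_j)^{a_j}\longleftarrow\prod_jM_j\times\bP^a .
\]
The left map is a cohomology isomorphism after inverting $z$, by Lemma \ref{lemma:loop}. The Eilenberg--Moore theorem gives $H^*(D)[z^{-1}]=H^*(\prod M_j)[z^{\pm1}]$. This proves (2).

When all $M_j=B$, we have $D\simeq B^N\times\bP^a$. The $E_2$ page then has no $z$-torsion, so the differentials vanish before localization. This proves (1).
\end{proof}

\section{Attaching a cell}

\subsection{Wedges of spheres}
Fix $d\geq3$ and put $M^{(r)}=B\vee(S^d)^{\vee r}$. Integer matrices give maps between these spaces which fix $B$, well defined up to homotopy. So $H^i(\cU(M^{(r)}))$ is a functor of the lattice $\Z^r$.

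Recall that a functor from lattices to $\Q$-vector spaces is \emph{polynomial} if its cross-effects vanish from some order on. Such a functor is a direct sum of Schur functors, and these form a semisimple category; see \cite[Chapter I, Appendix A]{Ma}. Its homogeneous part of degree $N$ is determined by its \emph{multilinear part}. This is the subspace of the value on $\Z^N$ on which doubling any one coordinate acts by $2$.

\begin{prop}\label{prop:detect}
For every $i$, the map
\[
H^i(\cU(M^{(r)}))\longrightarrow\bigoplus_{\tau\text{ of length}\leq i}H^*(G_\tau(M^{(r)}))[z^{-1}]
\]
has a left inverse which is natural in $\Z^r$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to multilinear classes.}
Thicken $M=M^{(N)}$ to an open subset of $\R^l$. Let $\Pi_j\subset M$ be the normal disc to the $j$-th sphere at a point other than the base point. It is a contractible, properly embedded submanifold of codimension $d$. Removing it deletes that sphere up to homotopy.

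Let $\Sigma\subset\cU(M)$ be the set of curves meeting all the $\Pi_j$. Its complement is the union of the open sets $\cU(M\setminus\Pi_j)$. By Mayer--Vietoris, the $N$-th cross-effect at $(\Z,\ldots,\Z)$ is
\[
H^i(\cU(M),\cU(M)\setminus\Sigma).
\]
The codimension of $\Sigma$ is at least $N(d-2)$, so this vanishes for $N>i$. Thus the source is polynomial of degree at most $i$. The target is polynomial by Proposition \ref{prop:LH}(2).

By semisimplicity, it suffices to prove the following. If a multilinear class $\eta\in H^*(\cU(M))$ vanishes in $H^*(G_\tau(M))[z^{-1}]$ for all $\tau$ of length $N$, then $\eta=0$. This is clear for $N=0$.

\emph{Step 2: we may take $d$ large.}
Write $M=M_0\vee S^d$. The bar construction $M_0\vee(S^d)^{\vee\bullet}$ has realization $M_0\vee S^{d+1}$. Lemma \ref{lemma:local}(1) gives a spectral sequence
\[
E_1^{p,*}=H^*(\cU(M_0\vee(S^d)^{\vee p}))\ \Longrightarrow\ H^*(\cU(M_0\vee S^{d+1})).
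\]
The degree two map of $S^d$ acts on it. The eigenspace for $2$ in $E_1$ is the linear part, whose normalized complex is concentrated in $p=1$. So restriction to the $1$-skeleton of the realization identifies the parts linear in $S^{d+1}$ and in $S^d$, with a shift of degree by one.

The same restriction is defined for $G_\tau$. By Proposition \ref{prop:LH}(2), it too is an isomorphism on linear parts after inverting $z$. Apply this repeatedly to each sphere. We may then assume that $\eta$ has degree $N(d-2)+k$, with $k$ fixed and $d>k+3$.

\emph{Step 3: the incidence space.}
Let $\cC^N\to\cU(M)$ be the fiber power of the universal curve. Let $I\subset\cC^N$ be defined by $\varphi(y_j)\in\Pi_j$ for all $j$. On $I$ the points $y_j$ are distinct. By versality $\cC^N$ is smooth there, and $I$ is a co-oriented submanifold of codimension $Nd$.

The proper map $I\to\cU(M)$ has image $\Sigma$. It is an embedding outside a locus of codimension at least $d-2$ in $I$, where a second intersection or a degenerate derivative occurs. The Thom isomorphism therefore gives a class $\omega\in H^k(I)$ with
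\[
\eta=\int_{\cC^N/\cU(M)}\Omega,
\]
where $\Omega\in H^*(\cC^N,\cC^N\setminus I)$ is the Gysin image of $\omega$.

Stratify $I$ by the type of $(y_1,\ldots,y_N)$. Let $I_\tau$ be the finite cover of a stratum on which branches are ordered. Since the $\Pi_j$ are contractible, $I_\tau\simeq Q_\tau(M)$. The normal bundle of the stratum is the sum of the tangent lines to the branches at those $y_j$ which are nodes or marked points. Its Euler class is a monomial in $z$. By Proposition \ref{prop:LH}(1) for $M$, it is not a zero divisor. As in \cite{AB}, the Gysin sequences then show that
\[
H^*(I)\longrightarrow\bigoplus_\tau H^*(I_\tau)
\]
is injective. It remains to prove $\omega|_{I_\tau}=0$.

\emph{Step 4: restriction to discs.}
By Proposition \ref{prop:LH}(1), $\omega|_{I_\tau}$ extends to a class $\tilde\omega$ on $\cU_\tau(M)$. If $e_j$ is the Thom class of $\Pi_j$, the restriction of $\Omega$ to $\cU_\tau(M)$ is $\tilde\omega\prod_j\ev_j^*e_j$.

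Let $M_j\subset M$ be the wedge of $B$ and the $j$-th sphere. Pull $\eta$ back to $G_\tau(M_1,\ldots,M_N)$. There a curve can meet $\Pi_j$ only inside the discs at $y_j$. So the fiber integral is a sum of integrals over products of discs, one for each choice of branches. For a disc bundle with Euler class $z_b$, the integral of a class supported in the interior, multiplied by $z_b$, is its restriction to the center. After inverting $z$ we obtain
\[
0=\eta=\prod_{j=1}^N\Big(\sum_{b\text{ branch at }y_j}\frac1{z_b}\Big)\cdot\tilde\omega\prod_j\ev_j^*e_j .
\]

By Proposition \ref{prop:LH}(2), the first factor is not a zero divisor. Expand $\tilde\omega$ in the basis given there. Since $e_j$ annihilates $H^{>0}(M_j)$, the equation says that every coefficient has zero component in $H^0(\prod M_j)[z^{\pm1}]$.

Hence $\tilde\omega$ restricts to a $z$-torsion class on $Q_\tau(B)$, and this class is zero by Proposition \ref{prop:LH}(1). Finally $Q_\tau(B)\to Q_\tau(M)$ is $(d-3)$-connected by general position, and $k<d-3$. So $\omega|_{I_\tau}=0$.
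\end{proof}

\subsection{Homologically trivial cells}

\begin{thm}\label{thm:cell}
Let $d\geq3$, and let $\alpha:S^d\to B$ be zero in $H_d(B;\Q)$. Put $B'=B\cup_\alpha e^{d+1}$. Then $H^*(\cU(B'))\to H^*(\cU(B))$ is surjective.
\end{thm}

\begin{proof}
The space $B'$ is the realization of the bar construction $M^{(\bullet)}$. Its first face map applies $\alpha$ to the first sphere, the inner ones fold two adjacent spheres, and the last one collapses the last sphere. Lemma \ref{lemma:local}(1) gives a first quadrant spectral sequence
\[
E_1^{p,*}=H^*(\cU(M^{(p)}))\ \Longrightarrow\ H^*(\cU(B')),
\]
whose edge map is the map in the statement. It maps to the spectral sequence ${}'E$ with
\[
{}'E_1^{p,*}=\prod_\tau H^*(G_\tau(M^{(p)}))[z^{-1}].
\]

We first examine ${}'E$. Multiply by cocycles representing the basis of Proposition \ref{prop:LH}(2), after clearing denominators. This identifies the factor indexed by $\tau$ with a sum of shifted copies of the spectral sequence of $(M^{(\bullet)})^N$, tensored with $\Q[z^{\pm1}]$. Since $\alpha$ is zero in homology, two things follow.

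First, the cosimplicial vector space ${}'E_1$ is the same as for constant $\alpha$. Second, the $E_2$ page for $(M^{(\bullet)})^N$ is $(H^*(B)\oplus\Q[-d-1])^{\otimes N}$, by the Eilenberg--Zilber theorem. It has the same dimension as its abutment $H^*(B')^{\otimes N}$. Thus ${}'E$ degenerates at its second page.

By Proposition \ref{prop:detect}, $E_1\to{}'E_1$ is injective. So the cosimplicial structure on $E_1$ is also the same as for constant $\alpha$. In particular $d_1=0$ on $E_1^{0,*}$, and all structure maps are induced by integer matrices. The left inverse in Proposition \ref{prop:detect} is therefore cosimplicial, and $E_2\to{}'E_2$ is injective.

It follows by induction that $d_r=0$ on $E_r$ for all $r\geq2$. Every class in $E_1^{0,*}=H^*(\cU(B))$ survives.
\end{proof}

\begin{cor}\label{cor:top}
If $f_1,f_2:S\to B$ satisfy \eqref{eqn:hyp}, they induce the same map $H^*(\cU(B))\to H^*(\cU(S))$.
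\end{cor}

\begin{proof}
For $d=3,4,\ldots$ in turn, attach finitely many $(d+1)$-cells to kill the kernel of the rational Hurewicz map in degree $d$. Call the resulting space $B_1$. Its rational Hurewicz map is injective, and $\pi_2(B_1)=\pi_2(B)$. By Theorem \ref{thm:cell} and passage to the union, $H_*(\cU(B))\to H_*(\cU(B_1))$ is injective.

Choose an injection of $\pi_2(B)$ into a group $\Gamma=(\pi_2(B)\otimes\Q)\oplus(\Q/\Z)^m$ which is the natural map on the first summand. Choose also left inverses to the rational Hurewicz maps of $B_1$. These define cohomology classes, and hence a map
\[
\rho:B_1\longrightarrow B_2=K(\Gamma,2)\times\prod_{d\geq3}K(\pi_d(B_1)\otimes\Q,d).
\]
It is a rational equivalence and is injective on $\pi_2$. By Lemma \ref{lemma:local}(2), $H_*(\cU(B))$ injects into $H_*(\cU^\flat(B_2))$.

Since $\Gamma$ is divisible, $H^2(S;\Gamma)=\Hom(H_2(S;\Z),\Gamma)$. So \eqref{eqn:hyp} implies that $\rho f_1$ and $\rho f_2$ are homotopic. A homotopy does not change the degrees of the components of a curve. The two maps $\cU(S)\to\cU^\flat(B_2)$ are therefore homotopic, and the corollary follows.
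\end{proof}

\section{Computing invariants on a Hamiltonian fibration}

\subsection{Virtual classes}\label{section:vir}
We describe the construction of \cite{AMS,HS} in a form suited to noncompact targets and to parameters. On moduli spaces we use \v Cech cohomology.

Let $Z\to R$ be a submersion onto an oriented manifold. Suppose its fibers carry an almost complex structure which is tamed, on each compact set, by a closed $2$-form on $Z$. Let $\cM$ be an open subset of the space of stable maps to the fibers. For $\cB=\cB_P$, let $\cM_\cB$ be the space of pairs $(b,u)$ with $u:C_b\to Z$ in $\cM$.

Let $W$ be an oriented vector space of finite even dimension. Let $\nu$ be a linear map from $W$ to the antilinear bundle maps $T_P\to T_{Z/R}$ over $P\times Z$. The \emph{thickening} $T$ is the set of solutions $(b,u,w)$ of
\[
\bar\partial u+\nu(w)|_{C_b}=0
\]
at which the linearization in $u$, $w$ and the point of $R$ is surjective. For large $W$ it contains any given compact subset of $\cM_\cB$.

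Besides Gromov compactness, our only analytic input is the gluing theorem \cite[Appendix B]{Pa}, \cite[Theorems 3.5 and 3.6]{Sw}. It says that surjectivity is an open condition and that $T$ is a topological manifold, smooth relative to $\cB$. In particular $T\to\cB$ is a topological submersion, and the implicit function theorem holds along its fibers. We orient $T$ in the usual way.

The theorem is stated for one target, with perturbations supported away from the nodes. Two standard devices give the form above. By Gromov's graph construction, $\nu(w)$ is absorbed into an almost complex structure $J_w$ on $P\times Z$. A family of targets, which we may take over an open subset of $\C^k$, is treated by mapping to its total space and adding perturbations that project isomorphically to $H^1(C,\sO)^k$. These vanish on solutions.

Capping $[T]$ with the Thom class $\Th_W$ defines a Borel--Moore class $[\cM_\cB]^{\vir}$. It does not depend on $W$, because two thickenings are cut out transversally in the one for the direct sum. For the same reason it is compatible with Gysin restriction to submanifolds of $R$.

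For a curve $C$, let $\Fr(C)$ be the complex manifold of pairs consisting of $b\in\cB$ and an isomorphism $C\cong C_b$. A \emph{gauge class} over a compact set $K\subset\cM$ is a class $\theta\in H^*_c(\cM_\cB|_K)$, of degree $\dim_\R\Fr(C)$, whose integral over $\Fr(C)$ is $1$ for every $(C,u)\in K$.

\begin{lem}
Gauge classes exist for large $P$.
\end{lem}

\begin{proof}
Choose a line bundle $L_0$ near the images of the curves in $K$ whose Chern class is represented by a taming form. Let $L$ be a high power of $\omega_C(\sum x_i)\otimes u^*L_0^3$. Every holomorphic structure on $L$ is then very ample with $H^1=0$.

Let $\widehat\cM$ parametrize points $(b,u)\in\cM_\cB|_K$ such that $H^0(\sO_P(1))\to H^0(C_b,\sO(1))$ is onto, together with an isomorphism $\sO(1)_{x_1}\cong L_{x_1}$ and a homotopy class of extensions to a topological isomorphism on $C_b$. It is \'etale over a $\C^*$-bundle on $\cM_\cB|_K$.

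Up to finite automorphism groups, $\widehat\cM\to K$ is a topological submersion. Its fiber is a bundle over the affine space of Lemma \ref{lemma:embed}, with fiber the space of surjections $H^0(\sO_P(1))\to H^0(C,L)$. Its connectivity tends to infinity with $\dim P$. By Poincar\'e duality, its compactly supported cohomology vanishes in a long range below the top degree.

The space $K$ has finite dimension, being locally a finite quotient of a subset of a manifold. So the top class survives in the Leray spectral sequence. Integrating it along $\widehat\cM\to\cM_\cB|_K$ gives $\theta$.
\end{proof}

For a class $\xi$ with compact support in the interior of $K$, put
\[
\int_\cM^{\vir}\xi=\langle\theta\,\xi,[\cM_\cB]^{\vir}\rangle .
\]
Given a second choice $(\cB',\theta')$, form the fiber product of $\cB$ and $\cB'$ over the stack of curves. Thickenings pull back along its two projections, which are submersions. Integrating $\theta\theta'\xi$ along either projection shows that the two choices agree. If $\cM$ is regular, this is the ordinary integral.

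\begin{rmk}\label{rmk:HS}
The comparison just given also applies when a compact Lie group $G$ acts on the data, with finite stabilizers on $\cM_\cB$, and $\theta$ has integral one over $\Fr(C)/G$. A global Kuranishi chart \cite{HS} has this form. Its obstruction bundle is the sum of a space of perturbations and of summands which fix the line bundle and make the frame unitary, and $\theta$ is the Thom class of the latter. So for a closed symplectic manifold we obtain the invariants of \cite{HS}. We use their divisor and dilaton equations \cite{Hi}.
\end{rmk}

The next statement is due to Li--Tian \cite{LT} and Siebert \cite{Si} for their constructions. We check it for the one used here.

\begin{lem}\label{lemma:alg}
For a smooth projective variety $X$, these are the algebraic Gromov--Witten invariants.
\end{lem}

\begin{proof}
It suffices to identify $[\cM_\cB]^{\vir}$ with the flat pullback of the algebraic virtual class. Replace $X$ by $P\times X$ and work near the graphs of our maps. This changes $\cM_\cB$ by a smooth morphism with a section, and both classes by pullback. So we may assume $X\subset\Pp^m$, and impose $H^1(C,u^*\sO(1))=0$ throughout.

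Now $\cM_\cB$ is closed in the smooth space $\mathcal N$ of such maps to $\Pp^m$. The spaces $H^0(C,u^*N_{X/\Pp^m})$ form a vector bundle $\mathcal E$ on $\cM_\cB$. It contains the normal cone $\mathfrak C$ of $\cM_\cB$ in $\mathcal N$, and the algebraic class is $0^!_{\mathcal E}[\mathfrak C]$.

Let $Z\to\C$ be the deformation of $\Pp^m$ to the normal bundle of $X$. The space of maps to its fibers is the union of $\mathcal E$, lying over $0$, and the deformation of $\mathcal N$ to $\mathfrak C$. Away from $0$ it is regular. So its symplectic virtual class differs from the fundamental class of that deformation by a class supported over $0$. Gysin restriction to $0$ kills the difference. Hence $[\mathcal E]^{\vir}=[\mathfrak C]$. But $[\mathcal E]^{\vir}$ is the pullback of $[\cM_\cB]^{\vir}$, since the normal directions are unobstructed.
\end{proof}

\subsection{The universal classes}
Take $B$ open in $\R^l$. Fix a coupling form on $Y$ and a compatible almost complex structure on its fibers. Fix $\bar A\in H_2(Y)$ and $k_1,\ldots,k_n\geq0$.

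Let $T_0\to\cB_P$ be a thickening of maps to $S$. Its points are $J_w$-holomorphic graphs in $P\times S$. We also allow $T_0=\cB_P$, with $S$ replaced by a point and $W=0$. Let $E$ be a finite-dimensional affine family of smooth maps $P\times S\to\R^l$. Let $T\subset T_0\times E$ be the open set where $\varphi\in E$ sends the graph into $B$.

The connection given by the coupling form lifts $J_w$ to the total space of $\varphi^*Y$. This gives a family of targets as in Section \ref{section:vir}, with $R=W\times E$. Let $\cS_T$ be the open set of stable maps to these targets which have class $\bar A$ in $Y$, and whose projection to $P\times S$ stabilizes to a point of $T$. The map $\cS_T\to T$ is proper by Gromov compactness.

Let $\cY_T\to T$ be the pullback of $Y^n$ by evaluation at the marked points. By Poincar\'e duality there is a unique $\gamma_T\in H^*(\cY_T)$ with
\[
\int_{\cY_T}\xi\,\gamma_T=\int^{\vir}_{\cS_T}\ev^*\xi\prod_i\psi_i^{k_i}\qquad\text{for all }\xi\in H_c^*(\cY_T).
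\]

\begin{lem}\label{lemma:natural}
The classes $\gamma_T$ are compatible with pullback under the following operations: restricting $E$; projecting $T_0$ to $\cB_P$, when the maps in $E$ do not depend on $S$; and including $\cB_P$ in $\cB_{P_1}$ for $P\subset P_1$.
\end{lem}

\begin{proof}
Work over a compact subset of $T$. Choose a gauge class $\theta'$ for $\cS_T$, using $\cB'=\cB_{P'}$. Choose a space $W'$ of perturbations on $P'\times Y$, with values in $T_{Y/B}$, which makes the linearization in the directions of $F$ surjective.

Let $\cD_P$ be the space of triples $(b',b,\rho)$, where $\rho:C_{b'}\to C_b$ preserves markings, contracts some rational trees, and is an isomorphism elsewhere. It is a complex manifold, submersive over $\cB'$, since $H^1(\rho^*T_P)=0$. Inserting rational trees on which a map is constant preserves surjectivity of its linearization. So $T\times_{\cB_P}\cD_P$ is a regular space of maps to $P\times S$. It follows that $W'$ defines a thickening $\cT$ of $\cS_T$, and that
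\[
\cT\longrightarrow T\times_{\cB_P}\cD_P
\]
is an oriented topological submersion.

The formation of $\cT$, $\theta'$ and $\Th_{W'}$ commutes with each of the three base changes $T_1\to T_2$. By versality, each base change is locally a projection $T_2\times\R^m\to T_2$ or an inclusion $T_1\times0\subset T_1\times\R^m$, with the family of abstract curves independent of the factor $\R^m$. Hence $\cT_1\to\cT_2$ has the same local form. Fiber integration in the first case, and the Thom class of $\R^m$ in the second, show that Gysin pushforward commutes with the base change.
\end{proof}

Apply this to the manifolds \eqref{eqn:approx}. We obtain a class
\[
\gamma\in H^*(\cY),\qquad\cY=\cU(B)\times_{B^n}Y^n .
\]
For $\eta\in H^*(Y^n)$, let $\gamma(\eta)\in H^*(\cU(B))$ be the fiber integral of $\eta\gamma$.

\subsection{The formula}
Let $f:S\to B$ be smooth and $X=f^*Y$. Let $n\geq3$ and $\beta\in H_2(S)$. Choose a gauge class $\theta$ for $\bM_{g,n}(S,\beta)$, and a thickening $T_0$ containing its support. Let $c:T_0\to\cU(S)$ be the tautological map. None of these depends on $f$.

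\begin{prop}\label{prop:formula}
For $\sigma\in H^*(S^n)$ and $\eta\in H^*(Y^n)$,
\[
\sum_{A\mapsto(\beta,\bar A)}\int^{\vir}_{\bM_{g,n}(X,A)}\ev^*(\sigma\eta)\prod_i\psi_i^{k_i}
=\int_{T_0}\theta\,\Th_W\,\ev^*\sigma\cdot c^*\,\cU(f)^*\gamma(\eta).
\]
The sum is over the classes with images $\beta$ in $H_2(S)$ and $\bar A$ in $H_2(Y)$.
\end{prop}

\begin{proof}
Regard $T_0$ as the parameter space with $E=\{f\}$. Over a compact subset of $T_0$, approximate $f\circ u$ by a continuously varying member of a finite-dimensional space $E_0$ of maps $P\to\R^l$. Join this member to $f$ by a segment in $E_0\oplus\R f$. Lemma \ref{lemma:natural} shows that the pullback of $\gamma$ by $\cU(f)\circ c$ is $\gamma_{T_0}$. So the right side equals
\begin{equation}\label{eqn:sections}
\int^{\vir}_{\cS_{T_0}}\theta\,\Th_W\,\ev^*(\sigma\eta)\prod_i\psi_i^{k_i}.
\end{equation}

The factor $\Th_W$ restricts the integral to $w=0$. There the target is the product $P\times X$, and $\pi:X\to S$ is holomorphic. A point of the moduli space is a stable map $v:C'\to X$ together with a point of $\Fr(C)$, where $C$ is the domain of the stabilization of $\pi\circ v$. Indeed, an unstable component contracted by $v$ would give an unstable component of that stabilization.

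Choose a gauge class $\theta'$ and a thickening $T_X\to\cB'$ for the stable maps to $X$. We may use the same data for \eqref{eqn:sections}. The resulting thickening is open in $T_X\times_{\cB'}\cD_P$. So its virtual class is the pullback of the one for $X$ along a submersion with fibers $\Fr(C)$. The integral of $\theta$ over these fibers is $1$, and what remains is the left side.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{section:proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
Take $g=0$, $n=2$, $\bar A=0$ and $k_1=k_2=0$. Consider a line mapped constantly to the base point of $B$. Its stable sections of class zero are the constant sections, and these are regular. So $\gamma$ restricts to the diagonal class on the corresponding fiber $F\times F$ of $\cY$.

Let $\tau$ be the type with $y_j=x_j$ for $j=1,2$. Restrict $\cU_\tau(B)\to B\times B\times\bP^2$ to the first factor $B$. Let $e:\cU'\to B$ be the component containing our line. By Proposition \ref{prop:LH}(1), $e^*$ is injective.

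Over $\cU'$ we have $\cY=e^*Y\times F$. The K\"unneth components of $\gamma$ are classes on $e^*Y$ whose restrictions span $H^*(F)$. So the Serre spectral sequence of $e^*Y$ degenerates. The one for $Y$ injects into it at $E_2$, and therefore degenerates too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Delta_A$ be the difference of the two sides, viewed as a function of the insertions. Suppose first that $n\geq3$. Every insertion is a sum of products $\pi_1^*\sigma\cdot\tilde f_1^*\eta$, and $\Psi$ preserves the images of a class in $H_2(S)$ and $H_2(Y)$. By Corollary \ref{cor:top}, the right side of Proposition \ref{prop:formula} is the same for $f_1$ and $f_2$. Hence
\begin{equation}\label{eqn:sum}
\sum_{A\mapsto(\beta,\bar A)}\Delta_A=0 .
\end{equation}

All classes in this sum have the same area. So only finitely many are represented by genus $g$ stable maps to $X_1$ or $X_2$. Choose $D\in H^2(X_1)$ taking distinct values on them, and induct on $\sum k_i$. Add $m$ insertions of $D$ to \eqref{eqn:sum}. The divisor equation multiplies $\Delta_A$ by $(D,A)^m$, up to terms with smaller $\sum k_i$, which vanish by induction. Thus $\sum_A(D,A)^m\Delta_A=0$ for all $m\geq0$, and every $\Delta_A$ is zero.

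Finally, invariants with $n<3$ are expressed through those with $n\geq3$. For $A\neq0$ this is done by the divisor equation, and for $A=0$ by the dilaton equation. Both equations are preserved by $\FF$ and $\Psi$.
\end{proof}

\section{An application to smooth projective fibrations}\label{section:appl}

A $\Pp^{r-1}$-fibration $X\to S$, with $r\geq 2$, has structure group $PGL_r$. It therefore defines a homomorphism
\[
w_X:H_2(S;\Z)\to\pi_1(PGL_r)=\Z/r .
\]
For $X=\Pp(V)$ this is $c_1(V)$ modulo $r$.

\begin{thm}\label{alg}
Let $S$ be a smooth projective variety. In each of the following cases, the algebraic descendant Gromov--Witten invariants of $X_1$ and $X_2$ agree in all genera under $\FF$ and $\Psi$.
\begin{enumerate}
\item $X_i=f_i^*Y$, where $Y\to B$ is a smooth projective morphism with connected fibers to a smooth simply connected variety, and the morphisms $f_i:S\to B$ satisfy \eqref{eqn:hyp}.
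\item $X_1,X_2$ are $\Pp^{r-1}$-fibrations with $w_{X_1}=w_{X_2}$, and there is an isomorphism of $H^*(S)$-algebras $H^*(X_1)\cong H^*(X_2)$ matching the relative canonical classes.
\item $X_i=\Pp(V_i)$, where $V_1,V_2$ have the same rank and rational Chern classes.
\end{enumerate}
\end{thm}

Case (3) is the theorem of \cite{F1}.

\begin{proof}
By Lemma \ref{lemma:alg} we may use symplectic invariants.

In (1), a relatively ample bundle gives a closed $(1,1)$-form on $Y$ which is K\"ahler on the fibers. Since $B$ is simply connected, the fibration is Hamiltonian. Adding a large multiple of a K\"ahler form on $S$ gives K\"ahler forms on the $X_i$ in the required deformation class. Theorem \ref{main} applies.

In (2), take $B=BPU(r)$. The class $h=c_1(T_{X_i/S})/r$ generates $H^*(X_i)$ over $H^*(S)$, with a unique relation
\[
h^r+c_2h^{r-2}+\cdots+c_r=0 .
\]
The coefficients are the pullbacks of generators of $H^*(BPU(r))$. So the given isomorphism implies $f_1^*=f_2^*$, and it coincides with $\FF$. The second condition in \eqref{eqn:hyp} is $w_{X_1}=w_{X_2}$.

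In (3), take $B=BU(r)$. Since $H_2(B;\Z)$ is torsion free, the first condition in \eqref{eqn:hyp} implies the second.
\end{proof}

The isomorphism in (2) is the hypothesis proposed after \cite[Question 1]{F1}. The Hirzebruch surfaces show that it is not sufficient by itself. By the theorem, adding the equality $w_{X_1}=w_{X_2}$ makes it sufficient.

\end{document}
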